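\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\Mfd}{\mathrm{Mfd}}
\newcommand{\Disc}{\mathrm{Disc}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\st}{\mathrm{st}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
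\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{indexthm}{Index Theorem and its converse}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Uniform rational concordance stability]{Uniform rational concordance stability and the converse of the Dwyer--Weiss--Williams index theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a compact smooth manifold of dimension at least $4$. We prove that a homotopy class of concordances of $M$ which has finite order in the stable concordance space has finite order after seven stabilizations. This holds in every degree and for every fundamental group. The same argument gives a rational converse of the Dwyer--Weiss--Williams index theorem in which the dimension of the fibers does not depend on the base, for fibrations with a section or with fibers of non-zero Euler characteristic.
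\end{abstract}

\maketitle

\section{Introduction}

A finitely dominated space with vanishing finiteness obstruction is homotopy equivalent to a compact smooth manifold. An $h$-cobordism of dimension at least $6$ with vanishing Whitehead torsion is a product. Both of these classical theorems have versions for families, formulated in Waldhausen's $A$-theory \cite{Wa85}.

Let $p\colon X\to Z$ be a fibration with homotopy finite fibers $X_b$. Its $A$-theory characteristic $\chi(p)$ is a section of the family $b\mapsto A(X_b)$, and its transfer $\tr(p)$ is a section of the family $b\mapsto Q((X_b)_+)$. The two families are related by the unit map $\eta\colon Q((X_b)_+)\to A(X_b)$.

\begin{indexthm}[{\cite[Theorem 8.5 and Part III]{DWW}}]
If $p$ is a bundle of compact smooth manifolds, then $\chi(p)\simeq\eta\circ\tr(p)$. Conversely, if $Z$ is a finite complex and $\chi(p)$ lifts along $\eta$, then $p$ is fiber homotopy equivalent to a bundle of compact smooth manifolds.
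\end{indexthm}

Raptis and Steimle \cite{RS} proved the first statement by means of cobordism categories, without ever leaving the dimension of the given fibers. The converse is different in nature. Let $C(M)$ be the space of concordances of a compact manifold $M$, let $\sigma\colon C(M)\to C(M\times I)$ be the stabilization map, and let $C^\infty(M)=\colim_k C(M\times I^k)$. The converse rests on the equivalence $C^\infty(M)\simeq\Omega^2\Wh(M)$ of \cite{WJR}, where $\Wh$ is the cofiber of $\eta$. One returns to finite dimensions through Igusa's theorem \cite{Ig} that $\sigma$ is $j$-connected if $\dim M\geq\max(2j+7,3j+4)$. So the bound for the dimension of the fibers grows with the dimension of the base. Likewise, the number of stabilizations known to trivialize a family of $h$-cobordisms with vanishing torsion grows with the number of parameters.

We show that rationally the number of parameters plays no role.

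\begin{mainthm}\label{thm:A}
Let $M$ be a compact smooth manifold of dimension at least $4$, and let $j\geq0$. If $x\in\pi_jC(M)$ has finite order in $\pi_jC^\infty(M)$, then $\sigma^7x\in\pi_jC(M\times I^7)$ has finite order.

More generally, if a map from a finite complex to $BC(M)$ is null-homotopic in $BC^\infty(M)$, then it is null-homotopic in the rationalization of the $H$-space $BC(M\times I^7)$.
\end{mainthm}

Thus, in all degrees, the torsion in $\pi_{j+2}\Wh(M)\otimes\QQ$ is a complete rational invariant of $\sigma^7x$.

Call a map $f\colon Z'\to Z$ a \emph{rational domination} if it admits a rational transfer. By this we mean that the augmentation $C_*(\mathrm{hofib}_b(f);\QQ)\to\QQ$ has a section as a map of families of chain complexes over $Z$. Such a map is surjective on homology with coefficients in any local system of rational vector spaces.

\begin{mainthm}\label{thm:B}
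Let $p\colon X\to Z$ be a fibration over a connected finite complex, whose fiber is homotopy equivalent to a connected finite complex of dimension at most $h$, where $h\geq3$. Assume that $p$ has a section, or that the fiber has non-zero Euler characteristic. If $\chi(p)$ lifts along $\eta$, then there are a finite complex $Z'$ and a rational domination $f\colon Z'\to Z$ such that $f^*p$ is fiber homotopy equivalent to a bundle of compact smooth manifolds of dimension $2h+8$.
\end{mainthm}

No improvement of Igusa's range can give Theorem \ref{thm:A}. Krannich and Randal-Williams \cite{KRW} showed that the rational stable range of $D^m$ is exactly $m-4$ for $m\geq10$, and this was extended to simply connected spin manifolds in \cite{GKK}. For $M=S^1\times D^{m-1}$, Lobo Fernandes and Mu\~noz-Ech\'aniz \cite{LM} found infinite-dimensional spaces of unstable classes in degrees near $m$. These papers compute in a range of degrees bounded in terms of $m$. Theorem \ref{thm:A} says that all stably trivial rational classes, of any degree and on any manifold, die within the same number of steps.

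Both theorems follow from Theorem \ref{thm:destab}, on compactifying bundles of open manifolds. The idea is as follows. After adding many middle-dimensional handles, a moduli space of $(2n+1)$-manifolds acquires the homology of $Q(X_+)$, and the corresponding moduli space of homotopy types acquires the rational homology of $A(X)$. The Index Theorem then shows that a cycle of homotopy types which is smoothable in some dimension is homologous to a cycle of $(2n+1)$-manifolds. On the other hand, formality of the little discs operad lets us thicken any cycle of homotopy types to a cycle of open manifolds of dimension $2n+4$. The obstruction to compactifying these manifolds is rationally a homology invariant, so it must vanish.

The comparison of diffeomorphisms with self-embeddings after adding handles is due to Weiss \cite{We21}. It was delooped by Kupers \cite{Ku} and applied to concordances in \cite{Kr,KRW}; a stable precursor is \cite{Wa82}. The homology of the moduli spaces is provided by a preprint of Lobo Fernandes \cite{LF}, which extends \cite{GRW,BP}. Formality was used to simplify embedding calculus in \cite{ALV}. The closest precedent for Section \ref{sec:thick} is the null-homotopy of the double stabilization for automorphisms of the rational little discs operads, constructed by Krannich and Kupers \cite{KK2}.

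\medskip

Section \ref{sec:comp} constructs the obstruction to compactification, and Section \ref{sec:destab} states the destabilization theorem. The rational thickenings are the subject of Section \ref{sec:thick}. In Section \ref{sec:stable} we compute the stable homology and prove the destabilization theorem. Theorems \ref{thm:A} and \ref{thm:B} are deduced in Section \ref{sec:proofs}.

\section{Parametrized compactifications}\label{sec:comp}

Manifolds are smooth, boundaries are collared, and corners are rounded without comment. We identify $\RR$ with the interior of $I=[0,1]$. A moduli space is a classifying space for smooth families. Categories are $\infty$-categories, and limits, colimits and fibers are homotopical. A \emph{family} over a space $Z$ is a functor on the $\infty$-groupoid $Z$. A space is \emph{$\QQ$-acyclic} if it has the rational homology of a point.

\subsection{Open manifolds}
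Let $L$ be a compact $(d-1)$-manifold, $d\geq6$. An \emph{$L$-manifold} is a compact $d$-manifold $N$ with an embedding $L\subset\partial N$. It has \emph{handle dimension} $\leq k$ if it is obtained from $L\times I$ by attaching handles of index $\leq k$. We put $N^\circ=\inte N\cup\inte L$. Let $\cH(L)$ be the moduli space of those $L$-manifolds which are $h$-cobordisms on $L$. The component of $L\times I$ is $BC(L)$, and stabilization is given by $W\mapsto W\times I$.

Let $\Mfd_L$ be the category of $d$-manifolds with boundary $\inte L$, and embeddings which fix the boundary. A \emph{compactification} of $V\in\Mfd_L$ is an $L$-manifold $N$ with an equivalence $V\simeq N^\circ$ in $\Mfd_L$. It gives $V$ a simple homotopy type. We use three standard facts.
\begin{itemize}
\item[(i)] If $N_1$ is obtained from $N_0$ by attaching an $h$-cobordism along $\partial N_0\setminus L$, then $N_0^\circ\to N_1^\circ$ is an equivalence. This is the invertibility of $h$-cobordisms.
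\item[(ii)] The space $\Aut(N^\circ)$ is equivalent to the group of diffeomorphisms of $N^\circ$ fixing the boundary. Indeed, restricting such diffeomorphisms to a compact copy of $N$ is a fibration whose non-empty fibers are contractible spaces of open collars. Every equivalence is in its image, because an invertible cobordism becomes a product when its outer end is removed.
\item[(iii)] If $N$ has handle dimension $\leq d-3$, then the compactifications of $N^\circ$ with the simple homotopy type of $N$ form a connected space. This is the $s$-cobordism theorem.
\end{itemize}
By (ii), any construction which is natural for diffeomorphisms can be applied to families of such manifolds in $\Mfd_L$.

\subsection{The obstruction}\label{sec:obstruction}
For a manifold $O$ without boundary, let $\cH_c(O)$ be the moduli space of $h$-cobordisms on $O$ which are identified with $O\times I$ outside a compact set. This is a functor for embeddings of codimension $0$, and it takes disjoint unions to products. For compact $C$ we have $\cH(C)\simeq\cH_c(\inte C)$. Juxtaposition makes $\cH_c(\inte C\times\RR)$ a monoid. For $\dim C\geq5$ it is group-like, with the Whitehead group as its set of components.

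Put $\Lambda=L\times I^3$. Let $U\in\Mfd_\Lambda$ be diffeomorphic to $N^\circ\times\RR^3$ for some connected $L$-manifold $N$. Let $H_p(U)$ be the space of tuples
\[
0<t_0<\dots<t_p<1,\qquad W_i\in\cH_c\bigl(\inte U\times(t_{i-1},t_i)\bigr),\quad 1\leq i\leq p.
\]
Then $H_\bullet(U)$ is a semi-simplicial model for the bar construction of $\cH_c(\inte U\times\RR)$. We write $B\cH(U)$ for its realization, and treat the contractible subspace $H_0(U)$ as the base point.

Let $T_p(U)$ be the moduli space of such tuples together with a $(\Lambda\times I\times I)$-manifold $Y$ and a \emph{face} of $Y$, that is, an embedding of codimension $0$
\[
f\colon U\times(t_0,1)\times(0,1]\to Y.
\]
We require that $f$ restrict on $\partial U\times(t_0,1)\times(0,1]$ to the inclusion into $\Lambda\times I\times I$, and that it take $U\times(t_0,1)\times\{1\}$ into $\partial Y$. We also require that $f$ be a homotopy equivalence and that $\partial Y\to Y$ induce an equivalence of fundamental groupoids.

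The face map $d_0$ inserts $W_1$ into $Y$ along $f$ and restricts $f$ to $(t_1,1)$. The other face maps are those of $H_\bullet(U)$. Forgetting $(Y,f)$ is a map $T_\bullet(U)\to H_\bullet(U)$. A compactification $\overline U$ of $U$ gives the point $Y=\overline U\times I\times I$ of $T_0(U)$.

\begin{lem}\label{lem:torsor}
The space $|T_\bullet(U)|$ is contractible, and $T_0(U)$ is the fiber of $|T_\bullet(U)|\to B\cH(U)$ over the base point.
\end{lem}

\begin{proof}
By construction, $T_\bullet(U)$ is the bar construction for an action of the group-like monoid $\cH_c(\inte U\times\RR)$ on $T_0(U)$. So it suffices to show that one orbit map is an equivalence.

Let $C\subset\inte U$ be the copy of $N\times I^3$ obtained by shrinking along a collar. Fix $t_0$ and a closed interval $J\subset(t_0,1)$. For any $(Y,f)$, the submanifold $f(C\times J\times\{1\})$ of $\partial Y$ has a spine of codimension at least $3$. Its complement in $\partial Y$ therefore has the same fundamental group as $Y$. By Poincar\'e duality, $Y$ is an $h$-cobordism on $C\times J$. The remaining data are collars, so the resulting map $T_0(U)\to\cH(C\times J)$ is an equivalence.

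Now let $W$ act on $Y_0=(N\times I^3)\times I\times I$. Viewed as an $h$-cobordism on the bottom $(N\times I^3)\times I\times\{0\}$, the result is $W$, extended trivially. The new face $C\times J\times\{1\}$ lies to the right of the support of $W$. It slides over the right-hand end of $Y_0$ to the bottom, by an isotopy which does not depend on $W$. Up to a reflection of $J$, this identifies the orbit map with the equivalence $\cH_c(\inte U\times\RR)\simeq\cH(C\times J)$.
\end{proof}

Suppose we have a family of such manifolds $U_s$ over a space $S$, with morphisms $U_s\to U'$ to a fixed one. Suppose also that the family is compactified after pull-back along a map $S_0\to S$. We define the \emph{obstruction}
\[
o\colon S\xleftarrow{\ \simeq\ }\colim_{s\in S}|T_\bullet(U_s)|\longrightarrow\colim_{s\in S}B\cH(U_s)\longrightarrow B\cH(U').
\]
The compactifications lift $S_0$ to the $0$-simplices, so $o$ is a map of pairs $(S,S_0)\to(B\cH(U'),*)$. It is natural in all the data, including $U'$. For the identity of $U'$, Lemma \ref{lem:torsor} identifies $T_0(U')$ with the space of paths from $o$ to the base point.

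Let $K\subset L\times[-1,0]$ be a compact connected submanifold of codimension $0$ which contains a neighborhood of $L\times\{-1,0\}$. Gluing it to an $L$-manifold $N$ along $L\times\{0\}$ gives an $L$-manifold $K\cup N$. Similarly, for $V\cong N^\circ$ we obtain $K\cup V\cong(K\cup N)^\circ$, together with a natural morphism
\begin{equation}\label{eq:KV}
K\cup V\subset(\inte L\times[-1,0])\cup V\simeq V
\end{equation}
in $\Mfd_L$.

\begin{lem}\label{lem:glue}
The obstructions of $(K\cup V)\times\RR^3\to V\times\RR^3$ and of the identity of $V\times\RR^3$ are homotopic, naturally in $V$. The homotopy respects the null-homotopies given by $(K\cup N)\times I^3$ and $N\times I^3$, naturally in the compactification $N$ of $V$.
\end{lem}

\begin{proof}
Gluing $K\times I^5$ to $Y$ along $L\times I^5=\Lambda\times I\times I$ defines a semi-simplicial map $T_\bullet(V\times\RR^3)\to T_\bullet((K\cup V)\times\RR^3)$. It sends $N\times I^5$ to $(K\cup N)\times I^5$. It covers the map on $H_\bullet$ induced by $\inte V\subset\inte(K\cup V)$, and the composite of this inclusion with \eqref{eq:KV} is isotopic to the identity along the collar.
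\end{proof}

\begin{lem}\label{lem:hurewicz}
The space $B\cH(V\times\RR^3)$ is a double loop space. Its rationalization map factors, as a pointed map and naturally in $V$, through the Hurewicz map to $\Omega^\infty\widetilde C_*(B\cH(V\times\RR^3);\QQ)$.
\end{lem}

\begin{proof}
The space $\cH_c(\inte V\times\RR^4)$ is a group-like algebra over the little $4$-discs operad. Hence $B\cH(V\times\RR^3)\simeq\Omega^2G$ for a $2$-connected pointed space $G$, naturally in $V$.

Quillen \cite{Qu} identifies the homotopy theory of simply connected pointed rational spaces with that of connected differential graded Lie algebras. The rational $2$-sphere corresponds to the free Lie algebra on a class of degree $1$. So $\Omega^2G_\QQ$ is naturally $\Omega^\infty$ of a rational chain complex, namely the desuspension of the Lie model of $G$. By adjunction, a pointed map to such a space factors canonically through the Hurewicz map.
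\end{proof}

\section{The destabilization theorem}\label{sec:destab}

Let $n\geq3$, and let $L$ be a compact connected $2n$-manifold with non-empty boundary. Let $Z$ be a connected finite complex, $Z_0\subset Z$ a subcomplex, and $b_0\in Z_0$. Suppose we are given:
\begin{itemize}
\item[(a)] a family $(V_b)_{b\in Z}$ of connected manifolds in $\Mfd_L$;
\item[(b)] a family $(N_b)_{b\in Z_0}$ of compactifications of $V_b$, where $N_{b_0}$ has handle dimension $\leq n-1$;
\item[(c)] for some $r$, a family $(N'_b)_{b\in Z}$ of compactifications of $V_b\times\RR^r$ which extends $(N_b\times I^r)_{b\in Z_0}$.
\end{itemize}
By (c), the manifolds $V_b$ carry a locally constant simple homotopy type. Call a compactification of $V_b$ \emph{distinguished} if it has this simple homotopy type. For each $b$ the distinguished compactifications form a connected space, which contains $N_b$ if $b\in Z_0$.

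Let $T_b\subset T_0(V_b\times\RR^3)$ be the path component which contains $N\times I^5$ for distinguished $N$. This defines a family of connected simple spaces over $Z$, with a section $b\mapsto N_b\times I^5$ over $Z_0$.

\begin{thm}[Destabilization]\label{thm:destab}
This section extends to a section of the family of rationalizations $(T_b)_\QQ$ over $Z$.
\end{thm}

The point is that neither $r$ nor $\dim Z$ enters the conclusion. The proof is given in Section \ref{sec:proofdestab}.

\section{Rational thickenings}\label{sec:thick}

In this section $L$ is any compact $(d-1)$-manifold with $d\geq6$, and we put $\Lambda=L\times I^3$ and $e=d+3$. Let $\cS_L$ be the category of spaces under $L$ and over $BO(d)$, where $L\to BO(d)$ classifies $TL\oplus\RR$. The tangent bundle defines a functor $t\colon\Mfd_L\to\cS_L$.

\begin{prop}\label{prop:thick}
There are a category $\cN$ and a commutative diagram
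\[
\xymatrix{
\Mfd_L\ar[r]^{\times\RR^3}\ar[d]_t&\Mfd_\Lambda\ar[d]_q\ar[dr]^t\\
\cS_L\ar[r]^\Phi&\cN\ar[r]^u&\cS_\Lambda
}
\]
such that $u\Phi$ is induced by $BO(d)\to BO(e)$, and with the following property. Let $N$ be an $L$-manifold of handle dimension $\leq d/2$, and let $U=N^\circ\times\RR^3$. Then for every $U'\in\Mfd_\Lambda$ the map
\[
q\colon\Emb(U,U')\to\map_\cN(qU,qU')
\]
has $\QQ$-acyclic fibers.
\end{prop}

\begin{cor}\label{cor:thick}
For such $U$ and $U'$, the maps
\[
B\Aut(U)\to B\Aut(qU),\qquad\Emb(U,U')_{h\Aut(U)}\to\map_\cN(qU,qU')_{h\Aut(qU)}
\]
have $\QQ$-acyclic fibers.
\end{cor}

\begin{proof}
The map of endomorphism monoids is bijective on components, so $\Aut(U)\to\Aut(qU)$ has $\QQ$-acyclic fibers. The fiber of the first map is therefore simply connected with $\QQ$-acyclic loop space, and hence $\QQ$-acyclic. Each fiber of the second map fibers over it with $\QQ$-acyclic fibers.
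\end{proof}

The rest of the section proves Proposition \ref{prop:thick}.

\subsection{Discs}
Let $\Mfd_e$ be the category of $e$-manifolds without boundary and embeddings. Let $\Disc_e\subset\Mfd_e$ be the full subcategory of finite disjoint unions of copies of $\RR^e$, and let $\Fin_e$ be the category of finite sets over $BO(e)$. These are symmetric monoidal under disjoint union. The functor $t\colon\Disc_e\to\Fin_e$ is an equivalence on maximal subgroupoids. Its fibers on mapping spaces are products of configuration spaces of $\RR^e$, so they are simply connected.

Fiberwise rationalization factors a map with simply connected fibers into a map with $\QQ$-acyclic fibers, followed by a map with simply connected rational fibers. If $A$ is $\QQ$-acyclic and $G$ is simply connected and rational, then $G\simeq\map(A,G)$. So maps of the first kind have the unique left lifting property with respect to maps of the second kind, and the factorization is functorial. It also commutes with finite products and with base change. Applying it to each level of the Rezk nerve gives symmetric monoidal functors
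\[
\Disc_e\xrightarrow{\ q\ }\Disc_e^\QQ\longrightarrow\Fin_e.
\]

\begin{lem}\label{lem:discs}
There is a symmetric monoidal functor $\varphi\colon\Fin_d\to\Disc_e^\QQ$ with a monoidal equivalence $\varphi(tD)\simeq q(D\times\RR^3)$ for $D\in\Disc_d$. Its composite to $\Fin_e$ is induced by $BO(d)\to BO(e)$.
\end{lem}

\begin{proof}
Let $\mathbb E_3$ be the little $3$-discs operad, including its operation of arity $0$. By \cite[Theorem B]{FW}, its rationalization $\mathbb E_3^\QQ$ is the operad of Maurer--Cartan spaces of the graded Drinfeld--Kohno Lie algebras. The zero elements define a map of operads $\mathrm{Com}\to\mathbb E_3^\QQ$. Put
\[
\cO=\mathbb E_3\times_{\mathbb E_3^\QQ}\mathrm{Com}.
\]
All the spaces $\cO(k)$ are $\QQ$-acyclic, and $\cO(0)$ and $\cO(1)$ are contractible.

Consider the square of restriction functors
\[
\xymatrix{
\CAlg(\Disc_e^\QQ)\ar[r]\ar[d]&\Alg_\cO(\Disc_e^\QQ)\ar[d]\\
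\CAlg(\Fin_e)\ar[r]&\Alg_\cO(\Fin_e).
}
\]
On each level of the Rezk nerves of the categories of operators, $\cO^\otimes\times[m]\to\mathrm{Com}^\otimes\times[m]$ has $\QQ$-acyclic fibers, while $(\Disc_e^\QQ)^\otimes\to\Fin_e^\otimes$ has simply connected rational fibers. By the unique lifting property, the square is cartesian.

In a cocartesian monoidal category, an algebra over a unital operad is the same as a functor on the underlying category of the operad \cite[Proposition 2.4.3.9]{HA}. So the lower functor is an equivalence, and hence so is the upper one.

The product with $\RR^3$ now gives a symmetric monoidal functor
\[
\Disc_d\to\Alg_{\mathbb E_3}(\Disc_e)\to\Alg_\cO(\Disc_e^\QQ)\simeq\CAlg(\Disc_e^\QQ),
\]
whose target is cocartesian. The functor $t\colon\Disc_d\to\Fin_d$ is the monoidal envelope of a map of unital operads, both with underlying category $BO(d)$. By the same proposition of \cite{HA}, our functor extends uniquely along $t$. Forgetting the algebra structure gives $\varphi$. The last assertion follows from the same uniqueness, with target $\Fin_e$.
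\end{proof}

\subsection{Manifolds}
We use the description of embedding calculus by presheaves and modules from \cite{BW,KK1}. For a manifold $O$ without boundary, let $\sE_O$ be the presheaf $\Emb(-,O)$ on discs of the same dimension. For a space $X$ over $BO(d)$, let $y_X$ be the presheaf $\map_{BO(d)}(-,X)$ on $\Fin_d$. Both constructions take disjoint unions to Day convolution products. Left Kan extension along a symmetric monoidal functor preserves these products.

Let $D$ run through the poset of open subsets of $O$ which are finite disjoint unions of discs. Those containing a given finite set form a cofiltered poset. The Seifert--van Kampen theorem \cite[Theorem A.3.1]{HA} therefore gives
\begin{equation}\label{eq:svk}
\colim_D\sE_D\simeq\sE_O,\qquad\colim_D\sE_{D\times\RR^3}\simeq\sE_{O\times\RR^3},\qquad\colim_Dy_{tD}\simeq y_{tO}.
\end{equation}
In particular, the canonical monoidal maps $(\times\RR^3)_!\sE_O\to\sE_{O\times\RR^3}$ and $t_!\sE_O\to y_{tO}$ are equivalences.

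Let $\cP$ be the category of presheaves on $\Disc_e^\QQ$ whose value at $\emptyset$ is contractible. Define symmetric monoidal functors to $\cP$ by $qO=q_!\sE_O$ for $O\in\Mfd_e$, and by $\Phi X=\varphi_!y_X$ for $X$ over $BO(d)$. By Lemma \ref{lem:discs} and \eqref{eq:svk}, there is a monoidal equivalence
\[
\Phi(tO)\simeq q(O\times\RR^3),\qquad O\in\Mfd_d.
\]
For $F\in\cP$, let $uF$ be the space $F(\RR^e)_{hO(e)}$ over $BO(e)$. The functor $u$ takes Day convolution to disjoint union and preserves weakly contractible colimits. Writing $\sE_O$ and $y_X$ as colimits of representables, we see that $uq\simeq t$ and that $u\Phi$ is induced by $BO(d)\to BO(e)$.

The manifold $\inte L\times\RR$ is an associative algebra in $\Mfd_d$. For $V\in\Mfd_L$, the collar makes $\inte V$ a module over it. The same holds for $\Lambda$. Let $\cN$ be the category of modules over $q(\inte\Lambda\times\RR)$ in $\cP$. In a cocartesian category, modules over an object are just objects under it. So on passing to modules, the functors above give the diagram of Proposition \ref{prop:thick}.

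\subsection{Embedding calculus}
It remains to analyze the fibers of $q$. Write $O'=\inte U'$.

First, for $D\in\Disc_e$, the map $\sE_{O'}(D)\to(qO')(D)$ is the fiberwise rationalization over $\map_{BO(e)}(tD,tO')$. If $O'$ is a union of discs, this holds by definition. In general, \eqref{eq:svk} shows that the map of fibers over a point is a colimit, over a weakly contractible category, of rationalizations of simply connected spaces. By van Kampen's theorem and by homology, such a colimit is again a rationalization of a simply connected space.

Now let $O\subset U$ run through the disjoint unions of an open collar of $\partial U$ and a finite union of discs $D_O$. As in \eqref{eq:svk}, we have $qU\simeq\colim_OqO$ in $\cN$. Moreover $qO$ is the free module on $D_O$. Hence
\[
\map_\cN(qU,qU')\simeq\lim_O\,(qO')(D_O).
\]
Let $k\leq d/2$ bound the handle dimension of $N$. Since $k\leq e-3$, embedding calculus converges \cite{GW,GK}, which means that $\Emb(U,U')\simeq\lim_O\sE_{O'}(D_O)$. The fiber of $q$ over a given point is therefore $\lim_OF(O)$, where $F(O)$ is the corresponding fiber of $\sE_{O'}(D_O)\to(qO')(D_O)$.

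Filter this limit by the number $i$ of discs. The stage $i=1$ is contractible. For $i\geq2$, a fiber of the map from the $i$-th stage to the previous one is a space of sections over the unordered configurations of $i$ points in $U$, prescribed near the fat diagonal and near the boundary \cite[Theorem 8.5 and Section 10]{We99}. Up to homotopy, these are sections over a finite CW pair of relative dimension $\leq ik$. The fiber of the bundle is a total fiber of the $i$-cube obtained by applying $F$ to the subsets of a set of $i$ discs.

For $\sE_{O'}$, the corresponding total fiber is $(i-1)(e-2)$-connected \cite{GW}. Applied to $O'$ with points removed, the same estimate covers all faces of the cube. So, after taking fibers over $\map_{BO(e)}(t(-),tO')$, all the iterated fibers of the cube are simply connected, and forming them commutes with rationalization. The total fiber for $qO'$ is thus the rationalization of the one for $\sE_{O'}$. It follows that the total fiber for $F$ is $((i-1)(e-2)-1)$-connected and has torsion homotopy groups.

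The space of sections is therefore $c_i$-connected, where $c_i=(i-1)(e-2)-1-ik$. We have $c_2=d-2k\geq0$, and $c_i$ increases strictly with $i$. As the CW pair is finite, the homotopy groups of the space of sections are torsion and its fundamental group is solvable. Hence it is $\QQ$-acyclic. So every stage of the tower is $\QQ$-acyclic, and so is the limit, because $c_i\to\infty$. This proves Proposition \ref{prop:thick}. \qed

\section{Stable homology}\label{sec:stable}

We return to the situation of Section \ref{sec:destab}, so $d=2n+1$.

\subsection{The moduli spaces}
Choose $K\subset L\times[-1,0]$ as in Section \ref{sec:obstruction}, as follows. Shrink $L\times[-1,0]$ slightly near a point of $\partial L\times(-1,0)$. Then form the boundary connected sum with a copy of $S^n\times D^{n+1}$, standardly embedded in a ball in the complement. Let $K_g$ be the union of $g$ consecutive copies of $K$.

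Fix $b\in Z$. Write $X=V_b$, and let $\theta\colon X\to BO(d)$ classify the tangent bundle. A \emph{$\theta$-structure} on an $L$-manifold $N$ is a morphism $tN^\circ\to tV_b$ in $\cS_L$. We consider three spaces.
\begin{itemize}
\item $B_g$ is the moduli space of spaces under $L$ and over $X$ which are equivalent to $K_g\cup V_b\simeq X\vee\bigvee_gS^n$. It is a component of the maximal subgroupoid of $(\cS_L)_{/tV_b}$.
\item $E_g$ is the component of the moduli space of $L$-manifolds with $\theta$-structure which contains $K_g\cup N$. Here $N$ is a distinguished compactification of $V_b$, and the $\theta$-structure comes from \eqref{eq:KV}.
\item $E'_g$ is the moduli space of $(L\times I^r)$-manifolds with a map to $X$ under $L$, whose underlying space lies in $B_g$.
\end{itemize}
There are maps $E_g\to E'_g\to B_g$, the first of which is the product with $I^r$. They commute with the maps which raise $g$ by gluing on $K$.

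The transfer and the $A$-theory characteristic, pushed forward to $X$, give maps $\tr\colon E_g\to Q(X_+)$ and $\chi\colon B_g\to A(X)$. Both are additive. Gluing on $K$ changes them by the image of a fixed point $c\in Q(L_+)$ of degree $(-1)^n$, and of $\eta(c)$, respectively. We subtract $gc$ and $g\eta(c)$, so that the maps become compatible, up to homotopy, as $g$ varies. They then land in path components $Q_0\subset Q(X_+)$ and $A_0\subset A(X)$ which are independent of $g$. Since $L$ does not depend on $b$, all these spaces, maps and homotopies form families over $Z$.

\begin{thm}[Lobo Fernandes]\label{thm:LF}
The map $\tr\colon\colim_gE_g\to Q_0$ is a homology isomorphism.
\end{thm}

This is a special case of \cite[Theorem B]{LF}, which says the following. Let $n\geq3$, and let $\Theta\colon(X,X^\partial)\to(BO(2n+1),BO(2n))$ be a tangential structure with $X^\partial$ connected and $(X,X^\partial)$ $1$-connected. Let $L$ be an object of the cobordism category of $\Theta$-manifolds with boundary, with $\partial L\neq\emptyset$. Consider the null-bordisms $N$ of $L$, with free boundary $\partial^hN$, such that $\partial^hN\to X^\partial$ is $n$-connected and $N\cup_{\partial^hN}X^\partial\to X$ is $(n+1)$-connected. If there are any, then their moduli space, stabilized by $K$, maps acyclically to the space of paths from $\emptyset$ to $L$ in the classifying space of the cobordism category.

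We take for $X^\partial$ the sphere bundle of $\theta$, so that a $\Theta$-structure is just a $\theta$-structure. The connectivity conditions hold for the manifolds in $E_g$, because $\partial^hN\to N$ and $N\to X$ are $n$-connected and $X^\partial\to X$ is $2n$-connected. By Genauer's theorem \cite{Ge} the path space is $Q(X_+)$, and the resulting map is the transfer; see \cite[Section 4.3]{RS}.

\subsection{Homotopy automorphisms}

\begin{prop}\label{prop:A}
The map $\chi\colon\colim_gB_g\to A_0$ is a rational homology isomorphism.
\end{prop}

Waldhausen's description of $A(X)$ as a plus construction lets $n$ tend to infinity. We have to show that this is rationally unnecessary.

Let $R=\mathbb Z[\pi_1X]$. Consider functors $T(P,P')$ from pairs of finitely generated free $R$-modules to rational vector spaces, which are contravariant in $P$, covariant in $P'$, and of finite degree in each variable. Say that $T$ has \emph{bidegree} $(a,a')$ if $T(m,1)=m^a$ and $T(1,m)=m^{a'}$ for all integers $m$. Every $T$ is a finite sum of such functors. Put $T_\infty=\colim_gT(R^g,R^g)$, which is a module over $GL(R)$.

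Call a $GL(R)$-module \emph{positive} if it has a finite filtration whose quotients are of the form $T_\infty$ with $a'>a$. Call it \emph{neutral} if the same holds with $a'=a$. Both classes are closed under tensor products and under symmetric and exterior powers of positive degree. The tensor product of a positive and a neutral module is positive.

\begin{lem}\label{lem:weights}
The homology of $GL(R)$ with coefficients in a positive module vanishes.
\end{lem}

\begin{proof}
It suffices to treat $T_\infty$, where $T$ has bidegree $(a,a')$ with $a'>a$. Let $\Psi$ be the fiber of $BGL(R)\to BGL(R)^+$. Scorichenko's theorem \cite{FP,Dj} states that, for any ring and any bifunctor of finite degree, $H_*(\Psi;T_\infty)$ is the Hochschild homology of the category of finitely generated projective modules with coefficients in $T$. Multiplication by $2$ is an endomorphism of the identity functor, so $T(2,1)$ and $T(1,2)$ induce the same map on Hochschild homology. Since $2^a\neq2^{a'}$, this homology vanishes. Now apply the Serre spectral sequence.
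\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:A}]
Let $B_g^\st=BGL_g(\Sigma^\infty_+\Omega X)$. For a point $X'\to X$ of $B_g$, take fiberwise suspension spectra over $X$ and form the fiber of the induced map. The result is the $n$-fold suspension of a free $\Sigma^\infty_+\Omega X$-module of rank $g$. This defines a map $B_g\to B_g^\st$.

By additivity, $\chi$ agrees, up to a translation and a sign, with the composite of this map and the standard map $B_g^\st\to A(X)$. In the colimit, the latter is acyclic onto a component \cite[Section 2.2]{Wa85}. So we must show that $B_\infty\to B_\infty^\st$ is a rational homology isomorphism.

For $P=R^g$ put $X_P=X\vee\bigvee_gS^n$, and let $F_P\simeq\bigvee_gS^n\wedge(\Omega X)_+$ be the fiber of $X_P\to X$. Homotopy classes of maps $X_P\to X_{P'}$ under and over $X$ correspond to homomorphisms $P\to P'$. As $n\geq3$, they are all fiberwise suspensions. Let $\Gamma_P$ be the space of sections of $X_P\to X$ relative to $L$. Restriction to $X\subset X_P$ gives a fiber sequence
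\begin{equation}\label{eq:aut}
\Aut'(X_P)\to\Omega B_g\to\Gamma_P,
\end{equation}
where $\Aut'$ denotes automorphisms under and over $X$. It has a section, given by the identity on the spheres. The pair $(X,L)$ has cells of dimension $\leq n-1$ and $F_P$ is $(n-1)$-connected, so $\Gamma_P$ is connected. Hence $\pi_1B_g=GL_g(R)=\pi_1B_g^\st$.

For $i\geq1$, the sequence \eqref{eq:aut} gives an exact sequence of $GL_g(R)$-modules
\[
0\to\Hom_R(P,\pi_{n+i}F_P)\to\pi_{i+1}B_g\to\pi_i\Gamma_P\to0,
\]
compatibly as $g$ varies. Here we used the suspension coordinate to translate the identity component of $\Aut'(X_P)$ to the component of the zero map. This translation is equivariant, because all automorphisms are homotopic to suspensions.

Since $F_P$ is a suspension, $\pi_*(\Omega F_P)\otimes\QQ$ is the free graded Lie algebra on the desuspension of $\widetilde H_*(F_P;\QQ)$. This homology is additive in $P$. The part of the left-hand term made of brackets of length $\ell$ therefore has bidegree $(1,\ell)$. The part with $\ell=1$ maps isomorphically to $\pi_{i+1}B_g^\st\otimes\QQ$, and the others map to zero.

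By induction over the cells of $(X,L)$, the functor $P\mapsto\pi_i\Gamma_P\otimes\QQ$ has a finite filtration by subquotients of finite sums of functors $\pi_m(F_P)\otimes\QQ$. So it has finite degree. It is covariant and vanishes at $0$, and therefore it gives a positive module.

We conclude that the higher rational homotopy groups of $B_\infty^\st$ are neutral, and that the rational homotopy groups of the fiber of $B_\infty\to B_\infty^\st$ are positive. This fiber is simply connected, because the map is surjective on $\pi_2$ by Freudenthal's theorem.

The rational homology of a simply connected Eilenberg--Mac\,Lane space consists of symmetric or exterior powers of its rationalized homotopy group. By Lemma \ref{lem:weights} and induction up the Postnikov tower, $B_\infty^\st$ has no homology with positive coefficients. Now go up the Moore--Postnikov tower of $B_\infty\to B_\infty^\st$. The reduced rational homology of each fiber is positive. Inductively, the Serre spectral sequence shows that each stage has no homology with positive coefficients, and has the same rational homology as the previous stage.
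\end{proof}

\subsection{Proof of Theorem \ref{thm:destab}}\label{sec:proofdestab}
For a family $F$ of spaces over $Z$, let $\HH^*(F)$ be the cohomology of $(Z,Z_0)$ with coefficients in the family of complexes $b\mapsto C_*(F_b;\QQ)$. For a map of families $F'\to F$, define $\HH^*(F,F')$ using the mapping cone. A map which is a rational homology isomorphism for each $b$ induces an isomorphism on $\HH^*$. Since $Z$ is finite, $\HH^*$ commutes with sequential colimits. A section of $F$, with a lift to $F'$ over $Z_0$, defines a class in $\HH^0(F,F')$.

The family $B_g$ has the section $b\mapsto K_g\cup V_b$, and $b\mapsto K_g\cup N_b$ lifts it to $E_g$ over $Z_0$. We obtain classes
\[
x_g\in\HH^0(B_g,E_g),
\]
and $x_g$ maps to $x_{g+1}$.

\medskip
\emph{Step 1: $x_g=0$ for large $g$.}
Apply the Index Theorem to the tautological bundles over the total spaces of the families $E_g$ and $E'_g$. On both, it gives a homotopy $\chi\simeq\eta\circ\tr$ over $Z$. By Theorem \ref{thm:LF} and Proposition \ref{prop:A}, the map
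\[
\colim_g\HH^*(E_g)\to\colim_g\HH^*(B_g)
\]
is thereby identified with $\eta_*\colon\HH^*(Q_0)\to\HH^*(A_0)$. This map is injective, since $\eta$ has a natural retraction \cite{Wa79}.

The boundary of $x_g$ in $\HH^1(E_g)$ maps to zero in $\HH^1(B_g)$. So it vanishes for large $g$, and then $x_g$ is the image of a class $\zeta\in\HH^0(B_g)$.

By hypothesis (c), the lift over $Z_0$ extends over $Z$ after passing to $E'_g$. Thus $x_g$ vanishes in $\HH^0(B_g,E'_g)$, and $\zeta$ comes from $\HH^0(E'_g)$. The Index Theorem for $E'_g$ now shows that $\chi_*\zeta$ lies in the image of $\eta_*$. After increasing $g$, the class $\zeta$ therefore comes from $\HH^0(E_g)$, and $x_g=0$. Fix such a $g$.

\medskip
\emph{Step 2: thickening.}
Put $U=(K_g\cup N_{b_0})^\circ\times\RR^3$ and $U'_b=V_b\times\RR^3$. The $L$-manifold $K_g\cup N_{b_0}$ has handle dimension $\leq n$, so Proposition \ref{prop:thick} applies to it. For each $b$, define $\widetilde B_g$ as the pull-back
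\[
\xymatrix{
\widetilde B_g\ar[r]\ar[d]&\Emb(U,U'_b)_{h\Aut(U)}\ar[d]^q\\
B_g\ar[r]^-\Phi&\map_\cN(qU,qU'_b)_{h\Aut(qU)}.
}
\]
Let $\widetilde E_g$ be the space of points $(N,\ell\colon tN^\circ\to tV_b)$ of $E_g$, together with a lift of $\Phi(\ell)$ along $q$ to an embedding $N^\circ\times\RR^3\to U'_b$. There is a map $\widetilde E_g\to\widetilde B_g$ covering $E_g\to B_g$.

By Proposition \ref{prop:thick} and Corollary \ref{cor:thick}, the maps $\widetilde E_g\to E_g$ and $\widetilde B_g\to B_g$ have $\QQ$-acyclic fibers. Hence
\[
\HH^0(\widetilde B_g,\widetilde E_g)\cong\HH^0(B_g,E_g).
\]
The map $K_g\cup V_b\to V_b$ is a morphism of $\Mfd_L$. By the diagram of Proposition \ref{prop:thick}, its product with $\RR^3$ lifts our section to $\widetilde B_g$, and compatibly to $\widetilde E_g$ over $Z_0$. The class $\widetilde x_g$ of this lift maps to $x_g$, so $\widetilde x_g=0$.

\medskip
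\emph{Step 3: the obstruction.}
The space $\widetilde B_g$ carries a family of open manifolds embedded in $U'_b$. Over $\widetilde E_g$ this family is compactified by the manifolds $N\times I^3$. Section \ref{sec:obstruction} gives a map of families of pairs
\[
o\colon(\widetilde B_g,\widetilde E_g)\to(B\cH(U'_b),*).
\]
Composing it with the lifted section gives a section $s$ of $b\mapsto B\cH(U'_b)$, with a null-homotopy over $Z_0$. Its Hurewicz image is $o_*\widetilde x_g=0$. By Lemma \ref{lem:hurewicz}, the null-homotopy extends over $Z$ after rationalizing each $B\cH(U'_b)$.

By Lemma \ref{lem:glue}, $s$ is the obstruction of the identity of $U'_b$, with the null-homotopy given by $N_b\times I^3$. By Lemma \ref{lem:torsor}, $T_0(U'_b)$ is the space of paths from $s(b)$ to the base point. So $(T_b)_\QQ$ is a component of the corresponding space of paths in $B\cH(U'_b)_\QQ$. The extended null-homotopy lies in this component over $b_0$, and hence everywhere, since $Z$ is connected. \qed

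\section{Proof of Theorems A and B}\label{sec:proofs}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:A}}]
The first statement follows from the second, applied to a map $S^{j+1}\to BC(M)$ which represents a multiple of $x$. For the second, we may assume that $M$ is connected. Choose $a\in\{1,2\}$ such that $L=M\times I^a$ has even dimension $2n$. Then $n\geq3$ and $\partial L\neq\emptyset$.

Let $Z_0\to BC(M)$ be the given map, and let $(W_b)_{b\in Z_0}$ be the resulting family of $h$-cobordisms on $L$. Let $Z$ be the cone on $Z_0$, and let $V_b=\inte L\times[0,\infty)$ be the constant family. The collar makes $W_b$ a compactification of $V_b$, and each $W_b$ is diffeomorphic to $L\times I$. Since $Z_0$ is finite, the family $W_b\times I^r$ extends over $Z$ for some $r$. So Theorem \ref{thm:destab} applies.

In this case a face is just a collar. Forgetting it identifies $T_b$ with $BC(L\times I^5)$, and the section over $Z_0$ with $b\mapsto W_b\times I^5$. Hence this map extends over the cone after rationalization. Finally, $a+5\leq7$.
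\end{proof}

Rational dominations are closed under composition. They include all maps which have a section after a fiberwise rational homology equivalence, and in particular all maps with $\QQ$-acyclic fibers. If $Z$ is finite, then the constant family $\QQ$ is a compact object among families of complexes over $Z$. So a rational domination from a connected CW complex to $Z$ restricts to a rational domination on some connected finite subcomplex, which may be chosen to contain a given point.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:B}}]
If the fiber has non-zero Euler characteristic, then the Becker--Gottlieb transfer \cite{BG} shows that $p$ is a rational domination. Its total space is homotopy finite, and $p^*p$ has a section. So we may assume that $p$ has a section.

Put $L_0=D^{2h-1}$ and $L=L_0\times I^3$. By the converse of the Index Theorem, $p$ is fiber homotopy equivalent to a smooth bundle of some dimension. Passing to the disc bundle of a vertical normal bundle, we make it fiberwise framed. The section then has a framed disc neighborhood, and after multiplying by $I$ this disc can be placed in the boundary. Multiplying by further intervals, we obtain a family of framed $(L\times I^r)$-manifolds $N'_b\simeq X_b$ with $\pi_1\partial N'_b=\pi_1N'_b$, where $r$ is as large as we wish.

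Fix $b_0\in Z$. Since $h\geq3$, the simple homotopy type of $N'_{b_0}$ is represented by a finite complex of dimension $\leq h$. Thickening its cells gives a framed $L_0$-manifold $N_0$ of dimension $2h$ and handle dimension $\leq h$, with a simple homotopy equivalence $N_0\to N'_{b_0}$. Put $N=N_0\times I^3$.

The section and the constant map to $BO(2h)$ make $(X_b)$ a family in $\cS_{L_0}$. Apply Proposition \ref{prop:thick} for $L_0$. The functor $\Phi$ gives a map $Z\to B\Aut(qN^\circ)$, and we pull back $B\Aut(N^\circ)$ along it. By Corollary \ref{cor:thick}, the pull-back maps to $Z$ with $\QQ$-acyclic fibers.

Passing to a finite subcomplex, we get a rational domination $Z_1\to Z$ from a connected finite complex, a point $b_1$ over $b_0$, and a family $(V_b)_{b\in Z_1}$ in $\Mfd_L$ with $V_{b_1}=N^\circ$. The functor $u$ provides an equivalence of families $tV_b\simeq X_b$ in $\cS_L$.

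By Smale--Hirsch theory and general position, the map
\[
\Emb\bigl(V_b\times\RR^r,(N'_b)^\circ\bigr)\to\map\bigl(t(V_b\times\RR^r),t(N'_b)^\circ\bigr)
\]
is at least $r$-connected. Take $r>\dim Z_1$. Then the equivalences $V_b\simeq X_b\simeq N'_b$ lift to a family of embeddings. For each of them, the complement of a compact core is an $h$-cobordism, by Poincar\'e duality and the condition on fundamental groups. So the $N'_b$ form a family of compactifications of $V_b\times\RR^r$. At $b_1$ the torsion vanishes, so this compactification is isomorphic to $N\times I^r$.

Apply Theorem \ref{thm:destab} to $(Z_1,\{b_1\})$, with $n=h+1$. It shows that the total space of the family $T_b$ rationally dominates $Z_1$. So does a finite subcomplex $Z'$ of it. The tautological manifolds $Y$ form a smooth bundle over $Z'$ with compact fibers of dimension $2n+6=2h+8$. Their faces give a fiber homotopy equivalence with the pull-back of $p$.
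\end{proof}

\begin{rem}
The section in Theorem \ref{thm:B} is needed as a place to attach the handles of $K$. The proof works whenever $p$ is a rational domination, and we do not know whether this hypothesis can be dropped. We do not claim that the numbers $7$ and $2h+8$ are optimal. The method gives no information about torsion, since Propositions \ref{prop:thick} and \ref{prop:A} and Lemma \ref{lem:hurewicz} all require rational coefficients.
\end{rem}

\end{document}
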